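\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\avg}{avg}

\title{Padded simplices and the translative Lebesgue covering problem\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A translation cover is a set in $\R^n$ that contains a translate of every set of diameter one. Jung showed in 1901 that the ball of radius $\sqrt{n/(2n+2)}$ is one. Makeev, and Bezdek and Connelly, showed that no convex translation cover has smaller mean width. We prove that in all sufficiently high dimensions this ball also has the least volume among convex translation covers, and is the only minimiser up to translation. The same statement is false in the plane. Without convexity we show that the ball is optimal up to an absolute constant factor, where the previous lower bound lost a factor $\exp(\Theta(\sqrt{n\log n}))$. Our test sets are regular simplices, shrunk slightly and then padded. One placement of a padded simplex supplies a whole box of placements of the shrunken one, and a count of such boxes confines the translations a small cover can use. An inequality averaged over all orientations then forces the cover to be the ball.
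\end{abstract}

\section{Introduction}

A set has diameter at most one if any two of its points are within distance one. The ball of radius $1/2$ is such a set, and so is the regular simplex of edge one, which reaches farther from its centre. Call $U\subset\R^n$ a \emph{translation cover} if it contains a translate of every such set. Lebesgue's problem of 1914 asks for a smallest convex cover when the sets may also be rotated and reflected; see \cite[Section~11.4]{BMP}. In the translative problem they must keep their orientation, and we ask for the least volume of a convex translation cover.

Upper bounds come from examples. The unit cube is a translation cover. By Jung's theorem \cite{Jung}, so is the ball $J_n$ of radius
\[
 r_n=\sqrt{\frac{n}{2n+2}},
\]
the circumradius of the regular simplex of edge one. In the plane the square is the smaller of the two, with area $1$ against $\pi/3$. So the ball is not always optimal, even though no part of it can be removed.

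Lower bounds come from test sets, that is, from particular sets of diameter one for which the cover has to find room. Makeev \cite{Makeev} and Bezdek and Connelly \cite{BC} proved that $J_n$ has the least \emph{mean width} among convex translation covers. This says nothing about volume, since a body of large mean width may be flat. For volume, the best bound in high dimensions that we know of is due to Arman, Bondarenko, Prymak and Radchenko \cite{ABPR}. They prove that a measurable cover $U$ satisfies
\begin{equation}\label{eq:abpr}
 \vol U\ge \exp\Bigl(-\sqrt{\tfrac54\,n\log n}-O\bigl(\sqrt{n/\log n}\bigr)\Bigr)\vol J_n ,
\end{equation}
even when rotations are allowed. They remark that $5/4$ can be lowered to $3/4$ for convex $U$.

For translation covers we close this gap.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that, for $n\ge n_0$, every convex translation cover $U\subset\R^n$ satisfies $\vol U\ge\vol J_n$. Equality holds only if $U$ is a translate of $J_n$.
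\end{theorem}

The first half of the proof does not need convexity, and gives the following.

\begin{theorem}\label{thm:measurable}
There is an absolute constant $c>0$ such that, in every dimension, every measurable translation cover $U\subset\R^n$ satisfies $\vol U\ge c\vol J_n$.
\end{theorem}

The obstacle is that each test set may be given its own translation. We deal with this in two stages. Section~\ref{sec:reduction} shows that a convex cover no larger than $J_n$ has to use nearly the same translation for nearly all of our test sets. Section~\ref{sec:certificate} shows that the remaining freedom is worth less to the cover than a small rotation of the test set is worth to us. Neither stage uses a computer.

\subsection{Provenance of the test sets}

The starting point is Mishra's lower bound for Lebesgue's planar problem \cite{Mishra}. Following a proposal of Gibbs \cite{Gibbs}, he enlarges the classical test polygons to bodies of constant width, which adds no placement parameters. He then handles a whole box of placements at once, through an eroded set that lies inside all of them.

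We borrow both steps. Our test sets are enlargements of a slightly shrunken regular simplex. The shrunken simplex lies inside every translate of the enlargement by a vector from a certain box. In \cite{Mishra} erosion makes a search finite. Here it turns the existence of one placement into a lower bound on a volume of placements, which can be compared with an expectation. Testing a high-dimensional cover against random sets is the approach of \cite{ABPR}.

Three things are added.
\begin{enumerate}
\item A padded simplex whose box of translations is large enough for the count to lose only a constant factor in the volume of the cover (Lemmas~\ref{lem:erosion} and~\ref{lem:count}).
\item A single test set that holds both a random padded simplex and a full simplex turned to suit the cover. The first controls the translation given to the second (Proposition~\ref{prop:certificate}).
\item An estimate showing that the gain from this turn exceeds all the error terms, apart from spherical harmonics of degree at most two, which the volume controls (Lemmas~\ref{lem:volume} and~\ref{lem:gain}).
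\end{enumerate}

\subsection{Related work on covers and extremal balls}

When rotations are allowed, $J_n$ is not optimal for any $n\ge2$: Lassak \cite{Lassak} observed that its intersection with a unit ball centred on its boundary is still a cover. Chen \cite{Chen} gives recent bounds for that problem in $\R^3$. Ahn, Bae, Cheong, Gudmundsson, Tokuyama and Vigneron \cite{Ahn} extend the planar mean width theorem to the rotated copies of an arbitrary convex figure.

Three of our tools have earlier sources. Eliminating a translation by a balanced combination of supporting half-spaces is the principle behind Lutwak's containment theorem \cite{Lutwak}. Combining a choice of rotation with spherical harmonics is how Kallus \cite{Kallus} proves that the three-dimensional ball is locally the worst symmetric body for lattice packing. Lemma~\ref{lem:BL} below is a Brascamp--Lieb inequality of the kind proved by Carlen, Lieb and Loss \cite{CLL} on the sphere, and by Barthe, Cordero-Erausquin, Ledoux and Maurey \cite{BCLM} on the rotation group. We include their heat flow argument for the case we need.

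\section{Preliminaries}

\subsection{Test sets}

From now on lengths are divided by $r_n$. Jung's ball becomes the unit ball $B$, with boundary $S$, and diameter one becomes diameter
\[
 d=\sqrt{2+2/n}.
\]

\begin{definition}
A \emph{test set} is a subset of $\R^n$ of diameter at most $d$. A \emph{cover} is a set that contains a translate of every test set.
\end{definition}

The dimension $n$ is assumed large throughout. The letters $c,C$ denote positive absolute constants, and $x\lesssim y$ means $x\le Cy$. We write $o(y)$ for a quantity of absolute value at most $\epsilon_n y$, where $\epsilon_n\to0$ depends on $n$ alone. Integrals and norms of functions on $S$ refer to the uniform probability measure $\sigma$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Frobenius norm. We fix
\[
 \kappa=1+\frac1n,\qquad \lambda=1-\frac{40}n,\qquad s=n^{-9/20},\qquad
 \eta=n^{-2/5},\qquad \varepsilon=\frac1{\log n}.
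\]

\subsection{Random simplices}

Fix unit vectors $u_0,\dots,u_n$ with $\ip{u_i}{u_j}=-1/n$ for $i\ne j$. For $\rho\in SO(n)$ put $v_i=\rho u_i$ and $T_\rho=\conv\{v_0,\dots,v_n\}$. This is a regular simplex of edge $d$, and
\begin{equation}\label{eq:frame}
 \sum_i v_i=0,\qquad \sum_i v_iv_i^{\mathsf T}=\kappa I .
\end{equation}
The symbols $\P$ and $\E$ refer to a uniformly random $\rho$, and $\avg_i$ stands for $\frac1{n+1}\sum_{i=0}^n$.

The vertices are not independent, but at the cost of about half the exponent they can be treated as if they were.

\begin{lemma}\label{lem:BL}
For every Borel set $E\subset S$ we have $\P(v_0,\dots,v_n\in E)\le\sigma(E)^{n/2}$.
\end{lemma}

\begin{proof}
Let $h$ be smooth and positive on $S$, and let $h_\tau=e^{\tau\Delta}h$ be its evolution under the heat equation. Put
\[
 L(\rho)=\sum_i\log h_\tau(v_i),\qquad \gamma_i=(\nabla\log h_\tau)(v_i),\qquad
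 p=\frac1{2\kappa},\qquad Q(\tau)=\E\,e^{pL}.
\]
For $a<b$ let $X_{ab}$ be differentiation on $SO(n)$ along left multiplication by the rotations of the $(a,b)$ coordinate plane. These flows preserve Haar measure. On a function of a single $v_i$, the operator $\sum X_{ab}^2$ acts as $\Delta$. Hence $\partial_\tau L=\sum X_{ab}^2L+\sum_i|\gamma_i|^2$, and integration by parts gives
\[
 Q'(\tau)=\E\Bigl[e^{pL}\Bigl(p\sum_i|\gamma_i|^2-p^2\sum_{a<b}(X_{ab}L)^2\Bigr)\Bigr].
\]
With $M=\sum_i\gamma_iv_i^{\mathsf T}$, equation \eqref{eq:frame} gives
\[
 \sum_{a<b}(X_{ab}L)^2=\tfrac12\|M-M^{\mathsf T}\|_F^2\le2\|M\|_F^2\le2\kappa\sum_i|\gamma_i|^2 .
\]
So $Q'\ge0$. Since $p(n+1)=n/2$, letting $\tau\to\infty$ yields $\E\prod_ih(v_i)^p\le(\int h)^{n/2}$. Letting $h$ decrease to the indicator of a compact set proves the lemma for compact sets. Open sets follow by exhaustion, and Borel sets by outer regularity.
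\end{proof}

\subsection{Spherical harmonics}

Write $\Pi_k$ for the projection onto spherical harmonics of degree $k$, and put $\Lambda_k=k(k+n-2)$. We use the following standard facts, for which see \cite{Groemer}. A Lipschitz function $f$ on $S$ has $\int|\nabla f|^2=\sum_k\Lambda_k\|\Pi_kf\|_2^2$. If $(x,y)$ is a uniformly random pair of unit vectors at angle $\beta$, then
\begin{equation}\label{eq:FH}
 \E f(x)f(y)=\sum_kG_k(\beta)\|\Pi_kf\|_2^2,\qquad
 G_k(\beta)=\E_\xi(\cos\beta+\mathrm i\xi\sin\beta)^k ,
\end{equation}
where $\xi$ is one coordinate of a uniform point of the unit sphere in $\R^{n-1}$.

We also use Beckner's inequality \cite{Beckner}: a harmonic $Y$ of degree $k$ satisfies $\|Y\|_4\le3^{k/2}\|Y\|_2$. By duality,
\begin{equation}\label{eq:low}
 \|\Pi_1f\|_2+\|\Pi_2f\|_2\lesssim\|f\|_{4/3}.
\end{equation}

\begin{lemma}\label{lem:pairs}
\leavevmode
\begin{enumerate}
\item[(a)] If $z\colon S\to\R^n$ is square integrable and has mean zero, then $\E|\sum_iz(v_i)|^2\lesssim n\int|z|^2$.
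\item[(b)] Let $f$ be Lipschitz on $S$. Put $g=\nabla f$, $\theta^2=\int|g|^2$, $N=\|\Pi_1f\|_2^2+\|\Pi_2f\|_2^2$ and
\[
 H=\ip{g(v_0)}{v_1}-\ip{g(v_1)}{v_0}.
\]
Then
\[
 (2-o(1))\theta^2-CnN\le n\,\E H^2\le C\theta^2,\qquad \E H^4\lesssim n^{-2}\int|g|^4 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=\arccos(-1/n)$ be the angle between two vertices, and put $\chi=\cos\alpha+\mathrm i\xi\sin\alpha$. Then $|\chi|\le1$, and $\E|\chi|^j\lesssim n^{-j/2}$ for $j=1,2,3$.

(a) We have $G_1(\alpha)=-1/n$, and $|G_k(\alpha)|\le\E|\chi|^2\lesssim1/n$ for $k\ge2$. Expand the square and apply \eqref{eq:FH} to each coordinate of $z$.

(b) Write $v_1=v_0\cos\alpha+e\sin\alpha$. Given $v_0$, the unit vector $e$ is uniform in $v_0^\perp$, and $\ip{g(v_0)}{v_1}=\ip{g(v_0)}{e}\sin\alpha$. The two upper bounds follow from the second and fourth moments of a coordinate on a sphere.

For the lower bound put $F(\beta)=f(v_0\cos\beta+e\sin\beta)$, so that $H=(F'(0)+F'(\alpha))\sin\alpha$. By \eqref{eq:FH}, $\E F(\beta)F(\beta')=\sum_kG_k(\beta-\beta')\|\Pi_kf\|_2^2$. Differentiating in both variables gives
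\begin{equation}\label{eq:H2}
 \E H^2=2\sin^2\alpha\,\Bigl(\frac{\theta^2}{n-1}-\sum_{k\ge1}G_k''(\alpha)\|\Pi_kf\|_2^2\Bigr).
\end{equation}
This is immediate for finite sums of harmonics. It extends to Lipschitz $f$ by approximation in the Sobolev norm, in view of the bounds on $G_k''$ that follow.

As a function of $\alpha$, the number $\chi$ satisfies $|\chi'|\le1$ and $\chi''=-\chi$. Hence $|G_k''(\alpha)|\le4$ for $k=1,2$, and $|G_k''(\alpha)|\le k^2\E|\chi|^{k-2}$ for $k\ge3$. The latter is $O(n^{-1/2})$ for $k=3,4$ and $O(k^2n^{-3/2})$ for $k\ge5$. Since $\Lambda_k/(n-1)\ge\max(1,k^2/n)$, we obtain
\[
 |G_k''(\alpha)|\lesssim n^{-1/2}\frac{\Lambda_k}{n-1}\qquad(k\ge3).
\]
Substituting these bounds in \eqref{eq:H2} finishes the proof.
\end{proof}

\section{The classical test and its ceiling}

It is useful to see first what the regular simplex gives when each vertex is measured in its own direction. Let $h_U$ denote the support function of $U$.

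\begin{proposition}\label{prop:ceiling}
Every compact convex cover $U$ satisfies $\avg_ih_U(v_i)\ge1$ for every $\rho$. These inequalities are also satisfied by a convex set of volume zero.
\end{proposition}

\begin{proof}
If $t+T_\rho\subset U$ then $h_U(v_i)\ge1+\ip t{v_i}$, and averaging over $i$ removes $t$ by \eqref{eq:frame}.

Now let $K$ be the $(n-1)$-dimensional ball of radius $2$ about the origin orthogonal to a unit vector $e$. Then $h_K(v)\ge2(1-\ip ve^2)$ for $v\in S$. By \eqref{eq:frame}, $\avg_ih_K(v_i)\ge2(1-1/n)\ge1$.
\end{proof}

Averaging the first statement over $\rho$ gives the mean width theorem of \cite{Makeev,BC}. The second statement shows that these inequalities alone give no bound on volume. To reach the volume we must use the actual normals of $U$. They need not sum to zero, so the translation no longer cancels, and it has to be controlled.

\section{Reduction to a nearly round cover}\label{sec:reduction}

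There are three steps. We pad the simplex, use the padding to confine the translations, and choose an origin from which the cover is described by one function on the sphere.

\subsection{The erosion estimate}

The simplex has two very different scales. Moving a vertex by about $n^{-1/2}$ in a direction spread evenly over the other vertices changes the edge lengths by only about $n^{-1}$. The padding exploits this.

\begin{definition}
For $\rho\in SO(n)$ put $\|y\|_\rho=\max_j|\ip y{v_j}|$. The \emph{box} and the \emph{padded simplex} are
\[
 P_\rho=\Bigl\{\sum_ic_iv_i:\ |c_i|\le\frac1n\Bigr\},\qquad X_\rho=\lambda T_\rho+P_\rho .
\]
\end{definition}

From the inner products of the $v_i$ and from \eqref{eq:frame},
\begin{equation}\label{eq:norms}
 \Bigl\|\sum_ic_iv_i\Bigr\|_\rho\le2\max_i|c_i|,\qquad |y|\le\sqrt n\,\|y\|_\rho .
\end{equation}
In particular, every $y\in P_\rho$ has $\|y\|_\rho\le2/n$ and $|y|\le2/\sqrt n$.

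\begin{lemma}[Erosion]\label{lem:erosion}
The set $X_\rho$ is a test set, and $\vol P_\rho\ge n^{-n}$. If $t+X_\rho\subset U$, then $t'+\lambda T_\rho\subset U$ for every $t'\in t+P_\rho$. Moreover, $X_\rho$ remains a test set after either of the following additions:
\begin{enumerate}
\item[(a)] the points $Qv_0,\dots,Qv_n$, where $Q$ is a rotation with $\|Qv_i-v_i\|_\rho\le2/n$ for all $i$;
\item[(b)] the point $(1-3s)u$, where $u\in S$ and $\|u\|_\rho\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion is immediate from the definition of $X_\rho$. The Gram matrix of $v_1,\dots,v_n$ has determinant $\kappa^{n-1}/n$, so $\vol P_\rho\ge(2/n)^nn^{-1/2}\ge n^{-n}$.

The set $X_\rho$ is the convex hull of the sets $\lambda v_i+P_\rho$, so in bounding distances it suffices to consider points of those sets. Let $\|y\|_\rho,\|y'\|_\rho\le2/n$ and $\beta\in\{\lambda,1\}$. For $i\ne j$, expanding the square and using \eqref{eq:norms} gives
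\[
 |\beta v_i+y-\lambda v_j-y'|^2\le\Bigl(1+\lambda+\frac2n\Bigr)+\frac{16}n+\frac{16}n<d^2 .
\]
For $i=j$ the distance is at most $40/n+4/\sqrt n$. The case $\beta=\lambda$ shows that $X_\rho$ is a test set. The case $\beta=1$ proves (a), because the points $Qv_i$ are at distance $d$ from each other.

For (b), let $y\in P_\rho$. Then $|\lambda v_i+y|^2\le1+8/n$, so
\[
 |(1-3s)u-\lambda v_i-y|^2\le(1-3s)+\Bigl(1+\frac8n\Bigr)+2s+\frac4{\sqrt n}\le2 .\qedhere
\]
\end{proof}

\subsection{Confining the placements}

In this subsection $U$ is a Borel cover with $\vol U\le\vol B$. We measure how well a point serves as a centre for $U$ by
\[
 \psi(t)=\frac{\vol(U\cap(t+B))}{\vol B}.
\]
Unit balls with well separated centres barely overlap, so $U$ cannot have many good centres.

\begin{lemma}\label{lem:centres}
For $0<q\le1$, the set $\{\psi\ge q\}$ is covered by fewer than $2/q$ balls of radius $L(q)=4\sqrt{\log(3/q)/n}$.
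\end{lemma}

\begin{proof}
Put $L=L(q)$. Two unit balls with centres at least $L$ apart meet in a set of volume at most $e^{-nL^2/8}\vol B=(q^2/9)\vol B$. Indeed, the intersection is empty or lies in a ball of radius $\sqrt{1-L^2/4}$.

Suppose that $\{\psi\ge q\}$ contains $m=\lceil2/q\rceil\le3/q$ points at mutual distances at least $L$. Inclusion and exclusion gives
\[
 1\ge\frac{\vol U}{\vol B}\ge mq-\frac{m^2}2\cdot\frac{q^2}9\ge\frac32,
\]
which is false. A maximal $L$-separated subset therefore has fewer than $2/q$ points, and the balls about them cover the set.
\end{proof}

\begin{lemma}\label{lem:count}
There is an absolute constant $C_1\ge1$ with the following property for all $0<q\le1$. Outside a set of rotations of probability at most $(C_1q)^{n/4}$, every $t$ with $t+X_\rho\subset U$ is such that $\psi>q$ somewhere on $t+P_\rho$.
\end{lemma}

\begin{proof}
Let $E_t$ be the set of $x\in S$ such that $t+\beta x\in U$ for almost every $\beta\in[0,\lambda]$. In polar coordinates about $t$ we get $\sigma(E_t)\le\lambda^{-n}\psi(t)\le e^{41}\psi(t)$. Put
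\[
 I(\rho)=\vol\{t:\ \psi(t)\le q\ \text{ and }\ v_0,\dots,v_n\in E_t\}.
\]
Suppose $t+X_\rho\subset U$ and $\psi\le q$ on $t+P_\rho$. The simplex $T_\rho$ contains the segments $[0,v_i]$, so Lemma~\ref{lem:erosion} gives $I(\rho)\ge\vol P_\rho\ge n^{-n}$.

On the other hand, Fubini's theorem and Lemma~\ref{lem:BL} give
\[
 \E I\le\int_{\{\psi\le q\}}(e^{41}\psi(t))^{n/2}\,dt .
\]
Put $q_j=2^{-j}q$. We have $L(q_j/2)^2\lesssim q_j^{-1/4}/n$ and $\vol B\le(2\pi e/n)^{n/2}$. So by Lemma~\ref{lem:centres},
\[
 \vol\{q_j/2<\psi\le q_j\}\le\frac4{q_j}L(q_j/2)^n\vol B\le C^nn^{-n}q_j^{-1-n/8}.
\]
Therefore
\[
 \E I\le C^nn^{-n}\sum_{j\ge0}q_j^{3n/8-1}\le n^{-n}(C_1q)^{n/4},
\]
and Markov's inequality completes the proof.
\end{proof}

Put $q_0=1/(2C_1)$. For $q=q_0$ the exceptional set in Lemma~\ref{lem:count} has probability less than one. Every $X_\rho$ has a translate in $U$, so there is a point $t_0$ with
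\begin{equation}\label{eq:t0}
 \psi(t_0)>q_0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:measurable}]
A measurable cover lies in a Borel cover $U$ of the same volume. For large $n$, either $\vol U>\vol B$, or \eqref{eq:t0} gives $\vol U>q_0\vol B$. In each of the finitely many remaining dimensions, a cover contains a ball of radius $d/2$, and so has volume at least $2^{-n/2}\vol B$.
\end{proof}

From here until the end of Section~\ref{sec:certificate}, \emph{$U$ is a compact convex cover with $\vol U\le\vol B$}.

\begin{definition}
Let $D=t_0+sB$. A rotation $\rho$ is \emph{confined} if every $t$ with $t+X_\rho\subset U$ lies in $D$.
\end{definition}

\begin{proposition}\label{prop:confine}
\leavevmode
\begin{enumerate}
\item[(a)] $\P(\rho\text{ is not confined})\le\exp(-cn^{21/20})$.
\item[(b)] If $U$ lies in some ball of radius $1+1/n$, then every $\rho$ is confined.
\item[(c)] $U\supset t_0+(1-4s)B$.
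\end{enumerate}
\end{proposition}

\begin{proof}
(a) By the Brunn--Minkowski inequality \cite{Schneider}, $\psi$ is log-concave. So $\{\psi\ge q_0/2\}$ is convex. By Lemma~\ref{lem:centres} it is covered by boundedly many balls of radius $O(n^{-1/2})$. Its diameter is therefore less than $C_2/\sqrt n$ for an absolute constant $C_2$. Thus $\psi<\psi(t_0)/2$ at distance $C_2/\sqrt n$ from $t_0$, and log-concavity gives
\[
 \psi(t)\le2^{-\sqrt n\,|t-t_0|/C_2}\qquad\text{for }|t-t_0|\ge C_2/\sqrt n .
\]
If $|t-t_0|>s/2$, then all of $t+P_\rho$ is at distance at least $s/4$ from $t_0$. On that set $\psi\le q:=2^{-n^{1/20}/(4C_2)}$. Apply Lemma~\ref{lem:count} with this $q$. Outside a set of probability $\exp(-cn^{21/20})$, every $t$ with $t+X_\rho\subset U$ lies within $s/2$ of $t_0$.

(b) Suppose $U\subset p+(1+1/n)B$ and $t+X_\rho\subset U$. Averaging $|t+\lambda v_i-p|^2$ over $i$ gives $|t-p|^2+\lambda^2\le(1+1/n)^2$, so $|t-p|\le10/\sqrt n$. Hence all such $t$, for all $\rho$, lie within $20/\sqrt n$ of one another. By the proof of (a), one of them lies within $s/2$ of $t_0$. So all of them lie in $D$.

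(c) Fix $u\in S$. The standard bound for spherical caps gives
\[
 \P(\|u\|_\rho>s)\le2(n+1)e^{-ns^2/2}=o(1).
\]
So there is a confined $\rho$ with $\|u\|_\rho\le s$. By Lemma~\ref{lem:erosion}(b), some translation $t$ carries both $X_\rho$ and $(1-3s)u$ into $U$, and then $t\in D$. Hence $h_U(u)\ge\ip{t_0}u+1-4s$. As $u$ was arbitrary, (c) follows.
\end{proof}

\subsection{The gauge}

We now fix the origin so that the mean normal of $U$ cannot help the cover. For $o\in D$ and $x\in S$, let $r_o(x)$ be the distance from $o$ to the boundary of $U$ in direction $x$. Choose $o\in D$ to maximise the continuous function $\int\log r_o\,d\sigma$, and translate so that $o=0$. Then
\begin{equation}\label{eq:inner}
 D\subset2sB,\qquad(1-5s)B\subset U .
\end{equation}

\begin{definition}
Let $\varphi(y)=\min\{\beta\ge0:y\in\beta U\}$ be the gauge function of $U$. On $S$ put $f=\varphi-1$. At the points of $S$ where $\varphi$ is differentiable, which is almost all of them, put $w=\nabla\varphi$. Then
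\[
 w(x)=(1+f(x))\,x+g(x),
\]
where $g$ is the spherical gradient of $f$. Finally put
\[
 \mu=\int f,\qquad\theta^2=\int|g|^2,\qquad N=\|\Pi_1f\|_2^2+\|\Pi_2f\|_2^2,\qquad\bar w=\int w .
\]
\end{definition}

\begin{lemma}\label{lem:gauge}
Write $f_-=\max(-f,0)$. For almost every $x\in S$,
\[
 \ip{w(x)}y\le1\ \ (y\in U),\qquad|w(x)|\le1+6s,\qquad f(x)\le6s,\qquad|g(x)|^2\le13s+2f_-(x).
\]
Moreover $\ip{\bar w}t\ge0$ for every $t\in D$.
\end{lemma}

\begin{proof}
Convexity and homogeneity give $\ip{w(x)}y\le\varphi(y)$, which proves the first inequality. By \eqref{eq:inner}, $\varphi$ has Lipschitz constant at most $1+6s$. This gives the next two. The fourth follows from $|g|^2=|w|^2-(1+f)^2$.

Let $t\in D$, and write $r(\tau)=r_{\tau t}(x)$. This function of $\tau\in[0,1]$ is bounded away from zero and Lipschitz, uniformly in $x$, and it satisfies $\varphi(\tau t+r(\tau)x)=1$. Where $w(x)$ exists, expansion at $\tau=0$ gives $(\log r)'(0)=-\ip{w(x)}t$, because $\ip{w(x)}x=1/r(0)$. By dominated convergence, $\int\log r_{\tau t}\,d\sigma$ has right derivative $-\ip{\bar w}t$ at $\tau=0$. This derivative cannot be positive, by the choice of origin.
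\end{proof}

\subsection{The bound from the volume}

The assumption $\vol U\le\vol B$ forces $\mu$ to be positive unless $U$ is the ball. We need this in quantitative form.

\begin{lemma}\label{lem:volume}
\leavevmode
\begin{enumerate}
\item[(a)] $0\le\mu\le6s$, and $\mu=0$ only if $U=B$.
\item[(b)] $N\lesssim\mu/n+s^{1/2}\mu^{3/2}$.
\item[(c)] $\|f\|_2^2\le\mu^2+\theta^2/(n-1)$, \ $nN\lesssim\theta^2\lesssim s$, \ and $\int|g|^4\lesssim s\theta^2+\mu^2$.
\item[(d)] $\P(\rho\text{ is not confined})=o(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In polar coordinates,
\[
 1\ge\frac{\vol U}{\vol B}=\int(1+f)^{-n}\ge\int e^{-nf},
\]
so $n\mu\ge\int(e^{-nf}-1+nf)$. The function $e^{-y}-1+y$ is at least $y^2/3$ for $y\le1$, and at least $y/3$ for $y\ge1$. Split $f=f^\flat+f^\sharp$, where $f^\flat=f\mathbf 1_{\{f\le1/n\}}$. Then
\begin{equation}\label{eq:split}
 \|f^\flat\|_2^2\le\frac{3\mu}n,\qquad\|f^\sharp\|_1\le3\mu,\qquad0\le f^\sharp\le6s .
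\end{equation}

(a) This follows from \eqref{eq:split} and Lemma~\ref{lem:gauge}, since $f$ is continuous.

(b) By \eqref{eq:low}, $N\lesssim\|f^\flat\|_2^2+\|f^\sharp\|_{4/3}^2$. By \eqref{eq:split}, $\int(f^\sharp)^{4/3}\lesssim s^{1/3}\mu$.

(c) The first inequality, and $nN\lesssim\theta^2$, hold because $\Lambda_k\ge n-1$ for $k\ge1$. Lemma~\ref{lem:gauge} gives
\[
 \theta^2\le13s+2\|f^\flat\|_2\lesssim s+\sqrt{s/n}\lesssim s .
\]
The same lemma gives $|g|^4\le15s|g|^2$ where $f_-\le s$, and $|g|^4\le225f^2$ elsewhere. Integrate, and use the bound on $\|f\|_2^2$.

(d) If $U\subset(1+1/n)B$, the probability is zero by Proposition~\ref{prop:confine}(b). Otherwise $f(x)\le-1/(2n)$ at some $x\in S$. Since $f$ is $2$-Lipschitz, $f\le-1/(4n)$ on the part of $S$ within distance $1/(8n)$ of $x$. The sphere is covered by at most $(17n)^n$ caps of that size, so this cap has measure at least $(17n)^{-n}$. By \eqref{eq:split}, $\mu\ge\exp(-Cn\log n)$. Now apply Proposition~\ref{prop:confine}(a).
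\end{proof}

\section{The averaged certificate}\label{sec:certificate}

It remains to prove that $\mu=0$. For each $\rho$ we turn the simplex slightly, in the direction that pushes its vertices out of $U$. We then add the supporting inequalities of $U$ at the vertices, with weights that almost cancel the translation.

For almost every $\rho$, the function $\varphi$ is differentiable at all the $v_i$. We write $f_i,g_i,w_i$ for the values of $f,g,w$ there.

\subsection{Turning the simplex}

\begin{definition}
Put $H_{ij}=\ip{g_i}{v_j}-\ip{g_j}{v_i}$, and
\[
 a_{ij}=\eta H_{ij}\mathbf 1_{\{|H_{ij}|\le n^{-2/3}\}},\qquad
 A=\sum_{i,j}a_{ij}v_jv_i^{\mathsf T},\qquad\delta_i=(e^A-I)v_i .
\]
The matrices $a=(a_{ij})$ and $A$ are skew-symmetric, so $e^A$ is a rotation.
\end{definition}

The truncation keeps the turned simplex close enough to share a test set with the padded one.

\begin{lemma}\label{lem:small}
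We have $\|\delta_i\|_\rho\le2/n$ for all $i$, and $\|A\|=o(1)$. Moreover
\[
 \E\|a\|_F^2\lesssim n\eta^2\theta^2,\qquad\E\avg_i|Av_i|^2\lesssim\eta^2\theta^2 .
\]
\end{lemma}

\begin{proof}
Put $\tau=n^{-16/15}$, so that $|a_{ij}|\le\tau$. For any $y$,
\[
 Ay=\sum_j\Bigl(\sum_ia_{ij}\ip{v_i}y\Bigr)v_j .
\]
Since $\sum_i|\ip{v_i}{v_l}|=2$, \eqref{eq:norms} gives $\|Av_l\|_\rho\le4\tau$. For general $y$ it gives $\|Ay\|_\rho\le2(n+1)\tau\|y\|_\rho\le\frac12\|y\|_\rho$. Summing the exponential series, $\|\delta_l\|_\rho\le8\tau\le2/n$.

By \eqref{eq:frame}, $\|A\|\le\kappa\|a\|\le\kappa(n+1)\tau=o(1)$, and
\[
 \avg_i|Av_i|^2=\frac{\|A\|_F^2}n\le\frac{\kappa^2\|a\|_F^2}n .
\]
Finally, $\E\|a\|_F^2\le\eta^2n(n+1)\E H_{01}^2\lesssim n\eta^2\theta^2$ by Lemma~\ref{lem:pairs}(b).
\end{proof}

\begin{lemma}\label{lem:gain}
Let $\om\omega_0,\dots,\omega_n$ be measurable functions of $\rho$ with $|\omega_i-1|\le\varepsilon$. Then
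\[
 \E\avg_i\omega_i\ip{w_i}{\delta_i}\ge\tfrac12\eta\theta^2-C\eta nN-o(\mu).
\]
\end{lemma}

\begin{proof}
We first reduce to the term linear in $A$. Put
\[
 R=e^A-I-A=\int_0^1(1-\beta)\,Ae^{\beta A}A\,d\beta .
\]
Because $A$ is skew-symmetric,
\[
 \ip{v_i}{Av_i}=0,\qquad|\ip{v_i}{Rv_i}|\le\tfrac12|Av_i|^2,\qquad|Rv_i|\le\tfrac12\|A\|\,|Av_i| .
\]
Since $w_i=(1+f_i)v_i+g_i$, it follows that
\[
 \bigl|\omega_i\ip{w_i}{\delta_i}-\ip{g_i}{Av_i}\bigr|\lesssim(\varepsilon+\|A\|)\,|g_i|\,|Av_i|+|Av_i|^2 .
\]
By Lemma~\ref{lem:small} and the Cauchy--Schwarz inequality, the right side has expected average $o(\eta\theta^2)$.

Now put $\gamma=\sum_lg_l$. Using $\ip{v_i}{v_l}=\kappa\mathbf 1_{\{i=l\}}-1/n$ and the skew symmetry of $a$, we find
\begin{equation}\label{eq:linear}
 \avg_l\ip{g_l}{Av_l}=\frac1{2n}\sum_{i,j}a_{ij}H_{ij}-\frac1{n(n+1)}\sum_{i,j}a_{ij}\ip\gamma{v_j}.
\end{equation}

The first term of \eqref{eq:linear} has expectation $\frac{n+1}2\,\eta\,\E\bigl[H_{01}^2\mathbf 1_{\{|H_{01}|\le n^{-2/3}\}}\bigr]$. By Lemmas~\ref{lem:pairs}(b) and~\ref{lem:volume}, the truncation loses little:
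\[
 n\,\E\bigl[H_{01}^2\mathbf 1_{\{|H_{01}|>n^{-2/3}\}}\bigr]\le n^{7/3}\,\E H_{01}^4
 \lesssim n^{1/3}(s\theta^2+\mu^2)=o(\theta^2+\mu).
\]
Here we used $\mu\le6s$ and $n^{1/3}s\to0$. By Lemma~\ref{lem:pairs}(b), the first term therefore has expectation at least
\[
 (1-o(1))\eta\theta^2-C\eta nN-o(\mu).
\]

By Cauchy--Schwarz and \eqref{eq:frame}, the second term of \eqref{eq:linear} is at most $Cn^{-3/2}\|a\|_F|\gamma|$ in absolute value. Integration by parts on the sphere gives $\int g=(n-1)\int f(x)\,x$. Hence $|\int g|^2\le n\|\Pi_1f\|_2^2\le nN$. Lemma~\ref{lem:pairs}(a), applied to $g-\int g$, now yields $\E|\gamma|^2\lesssim n\theta^2+n^3N$. By Lemma~\ref{lem:small}, the expected absolute value of the second term is at most
\[
 C\eta\theta\bigl(\theta/\sqrt n+\sqrt{nN}\bigr)\le\tfrac14\eta\theta^2+C'\eta nN .
\]
Adding the three estimates proves the lemma.
\end{proof}

\subsection{Balancing the normals}

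The average of the $w_i$ differs from $\bar w$ by a random error that is linear in the perturbation of the ball. The gain in Lemma~\ref{lem:gain} is quadratic. So we choose weights that make the error quadratic too.

\begin{lemma}\label{lem:weights}
There are measurable weights $\omega_i=\omega_i(\rho)$ with $|\omega_i-1|\le\varepsilon$ such that the residual $\nu=\avg_i\omega_iw_i-\bar w$ satisfies
\[
 s\,\E|\nu|=o(\mu+\eta\theta^2),\qquad\text{and}\qquad
 \E\avg_i\omega_if_i=\mu+o(\mu+\eta\theta^2).
\]
\end{lemma}

\begin{proof}
Put $z(x)=w(x)-x=f(x)x+g(x)$ and $z_i=z(v_i)$. The mean of $z$ is $\bar w$. By Lemma~\ref{lem:volume}(c),
\[
 \Theta^2:=\int|z|^2=\|f\|_2^2+\theta^2\lesssim\theta^2+\mu^2 .
\]
Define
\[
 \zeta=\sum_j(z_j-\bar w),\qquad b_i=\kappa^{-1}\ip\zeta{v_i},\qquad
 \hat b_i=b_i\mathbf 1_{\{|b_i|\le\varepsilon\}},\qquad\omega_i=1-\hat b_i .
\]
By \eqref{eq:frame}, $\sum_ib_iv_i=\zeta$ and $\sum_ib_i^2=|\zeta|^2/\kappa$. So Lemma~\ref{lem:pairs}(a) gives $\E\avg_ib_i^2\lesssim\Theta^2$.

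Substituting $w_i=v_i+z_i$ and using $\sum_iv_i=0$, we obtain
\[
 \nu=\avg_i(b_i-\hat b_i)v_i-\avg_i\hat b_iz_i .
\]
Since $|b_i-\hat b_i|\le b_i^2/\varepsilon$, this gives $\E|\nu|\lesssim\Theta^2/\varepsilon$. The first claim follows, because $s/\varepsilon=o(\eta)$ and $\mu\le6s$.

For the second claim, Cauchy--Schwarz and Lemma~\ref{lem:volume}(c) give
\[
 \Bigl|\E\avg_i\omega_if_i-\mu\Bigr|\lesssim\Theta\|f\|_2\lesssim(\theta+\mu)\Bigl(\mu+\frac\theta{\sqrt n}\Bigr).
\]
This is $o(\mu+\eta\theta^2)$, because $\theta$ and $\mu$ are $o(1)$ and $n^{-1/2}=o(\eta)$.
\end{proof}

\subsection{What the certificate establishes}

With the weights of Lemma~\ref{lem:weights}, define
\[
 Z(\rho)=\avg_i\omega_i\bigl(f_i+\ip{w_i}{\delta_i}\bigr)-2s|\nu| .
\]
This quantity does not involve any translation. If it is positive at a confined rotation, then some test set does not fit in $U$.

\begin{proposition}\label{prop:certificate}
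Wherever $Z$ is defined, $Z(\rho)\le1$. If in addition $\rho$ is confined, then $Z(\rho)\le0$.
\end{proposition}

\begin{proof}
The first bound follows from $f_i\le6s$, $|w_i|\le2$ and $|\delta_i|\le2/\sqrt n$.

Let $\rho$ be confined. By Lemmas~\ref{lem:small} and~\ref{lem:erosion}(a),
\[
 X_\rho\cup\{v_0+\delta_0,\dots,v_n+\delta_n\}
\]
is a test set. So some translation $t$ carries it into $U$. Since $t+X_\rho\subset U$, we have $t\in D$.

By Lemma~\ref{lem:gauge}, $\ip{w_i}{t+v_i+\delta_i}\le1$, that is,
\[
 f_i+\ip{w_i}{\delta_i}+\ip{w_i}t\le0 .
\]
Multiply by $\omega_i>0$ and average over $i$. The terms containing $t$ add up to $\ip{\bar w}t+\ip\nu t$. The first of these is nonnegative by Lemma~\ref{lem:gauge}. The second is at least $-2s|\nu|$ by \eqref{eq:inner}. Hence $Z(\rho)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Jung's theorem shows that $B$ is a cover. Let $U$ be a convex cover with $\vol U\le\vol B$, and suppose first that $U$ is closed. It has interior points and finite volume, so it is compact, and the preceding results apply.

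By Proposition~\ref{prop:certificate} and Lemma~\ref{lem:volume}(d), $\E Z\le o(\mu)$. By Lemmas~\ref{lem:gain} and~\ref{lem:weights},
\[
 \E Z\ge\mu+\tfrac12\eta\theta^2-C\eta nN-o(\mu+\eta\theta^2).
\]
For large $n$ these two inequalities give
\begin{equation}\label{eq:final}
 \mu\lesssim\eta nN .
\end{equation}
We use \eqref{eq:final} twice. With Lemma~\ref{lem:volume}(c) it gives $\mu\lesssim\eta s$. With Lemma~\ref{lem:volume}(b) it then gives
\[
 \mu\lesssim\bigl(\eta+\eta ns^{1/2}\mu^{1/2}\bigr)\mu
 \lesssim\bigl(\eta+\eta^{3/2}ns\bigr)\mu
 =\bigl(n^{-2/5}+n^{-1/20}\bigr)\mu .
\]
The implied constants are absolute and $\mu\ge0$. So $\mu=0$ once $n$ exceeds an absolute bound, and $U=B$ by Lemma~\ref{lem:volume}(a).

If $U$ is not assumed closed, its closure is a convex cover of the same volume. After a translation the closure is therefore $B$. The only translate of $T_\rho$ inside $B$ is $T_\rho$ itself. So $U$ contains every $T_\rho$, and hence $U=B$.
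\end{proof}

\section{Scope of the method}

\subsection{Other measures of size}

Let $V_j$ denote the $j$-th intrinsic volume. Thus $V_1$ is proportional to mean width, $V_{n-1}$ to surface area, and $V_n$ is volume.

\begin{corollary}
For $n\ge n_0$ and each $1\le j\le n$, the translates of $J_n$ are the only minimisers of $V_j$ among compact convex translation covers.
\end{corollary}

\begin{proof}
Alexandrov's inequality \cite{Schneider} states that every convex body $U$ satisfies
\[
 \Bigl(\frac{V_j(U)}{V_j(J_n)}\Bigr)^{1/j}\ge\Bigl(\frac{\vol U}{\vol J_n}\Bigr)^{1/n}.
\]
So $V_j(U)\le V_j(J_n)$ implies $\vol U\le\vol J_n$, and Theorem~\ref{thm:main} applies.
\end{proof}

The case $j=1$ is the theorem of \cite{Makeev,BC}, which holds in every dimension.

\subsection{The dimension}

Every constant in the proof is effective, but we have not computed $n_0$. The argument needs $n^{1/20}$ to exceed a large multiple of $\log n$, so the value it yields is enormous. Some restriction on $n$ is necessary, as the unit square shows. The proof gives no information about the exact minimum in any particular low dimension.

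\section{Related problems}

The most immediate question is the least admissible $n_0$. We do not know whether Theorem~\ref{thm:main} holds for $n=3$. The unit cube is no obstruction there, since $\vol J_3$ is about $0.962$.

A second question is whether convexity is needed. Theorem~\ref{thm:measurable} shows that giving it up saves at most a constant factor. We have not shown that it saves nothing. Convexity enters in the log-concavity of $\psi$ and in the supporting inequalities of Lemma~\ref{lem:gauge}.

A third question is whether regular simplices alone force the ball. This is a case of the convex Kakeya problem for a given shape, which asks for a smallest convex set containing that shape in every orientation; see \cite{Ahn,CCD} for the planar setting. Our proof does not decide it, because the padding is used both to count placements and to confine the turned simplex.

Finally, allowing rotations raises the number of placement parameters from $n$ to $n(n+1)/2$. The $n+1$ vertices of a simplex are then far too few for the count in Lemma~\ref{lem:count}. Our results therefore do not improve \eqref{eq:abpr} for Lebesgue's original problem.

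\end{document}
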